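\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[subsection]{{\rm T\sc heorem}}
\newtheorem{lemma}[subsection]{{\rm L\sc emma}}
\newtheorem{corollary}[subsection]{{\rm C\sc orollary}}
\newtheorem{proposition}[subsection]{{\rm P\sc roposition}}
\newtheorem{problem}[subsection]{Problem}
\newcommand\C{{\bf C}}
\newcommand\Q{{\bf Q}}
\newcommand\Z{{\bf Z}}
\newcommand\PP{{\bf P}}
\newcommand\cA{\mathcal A}
\newcommand\cD{\mathcal D}
\newcommand\cF{\mathcal F}
\newcommand\cL{\mathcal L}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cX{\mathcal X}
\newcommand\cZ{\mathcal Z}
\newcommand\Hom{\mathop{\rm Hom}\nolimits}
\newcommand\Hilb{\mathop{\rm Hilb}\nolimits}
\newcommand\Ap{\mathop{\rm Ap}\nolimits}
\newcommand\Pic{\mathop{\rm Pic}\nolimits}
\newcommand\rk{\mathop{\rm rank}\nolimits}
\newcommand\git{/\!\!/}

\begin{document}
\title[Discriminant and periods of varieties of sums of powers]{The discriminant and the periods of varieties of sums of powers of cubic fourfolds}
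\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Iliev and Ranestad proved that the variety $VSP(F,10)$ of presentations of a general cubic form in six variables as a sum of ten cubes is a hyperk\"ahler $4$-fold. We determine how far this family extends and which $4$-folds it contains. It extends to a smooth family of polarized hyperk\"ahler $4$-folds $X_F$ precisely over the complement of the hypersurface $\Delta$ of cubics apolar to a Veronese surface, and $\Delta$ has degree $832$. For every $F\notin\Delta$ that is a sum of ten cubes, $VSP(F,10)$ is birational to $X_F$. The period map is an isomorphism from $(\PP^{55}\setminus\Delta)/PGL_6$ onto the complement of the Heegner divisors of discriminant $2,8,10,12,18,22,32,34$ and $38$.
\end{abstract}
\maketitle
{\footnotetext{Mathematics Subject Classification 14J42 (Primary), 14J70, 14N07, 11F55 (Secondary)}}

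\section{Apolar schemes and symplectic 4-folds attached to cubic 4-folds}

\subsection{}\label{setup}
We work over $\C$, with a vector space $V$ of dimension $6$. A form $f\in S^3V$ defines a cubic $4$-fold $F$, which we regard as a point of $\PP=\PP(S^3V)=\PP^{55}$. A subscheme $Z\subset\PP(V)$ is \emph{apolar} to $F$ if its ideal annihilates $f$. For $Z=\{[l_1],\dots,[l_{10}]\}$ this says that $f$ is a linear combination of the $l_i^3$. The closure in $\Hilb_{10}\PP(V)$ of the set of reduced apolar schemes is $VSP(F,10)$. We write $Q_f\subset S^2V^*$ for the space of quadrics that annihilate $f$.

On the open set of schemes of length $10$ that impose independent conditions on cubics, apolarity to $F$ is the vanishing of a section of a bundle of rank $46$ (cf.\ \cite[\S3]{RV}). We call its zero scheme $\Ap(F)$. Let $\Hilb^\circ$ be the smaller open set where, in addition, $Z$ is Gorenstein and has embedding dimension at most $3$ at each point. Such schemes are smoothable and unobstructed, so $\Hilb^\circ$ is smooth and irreducible of dimension $50$ (cf.\ \cite{BE}, \cite[\S3]{RV}). The incidence
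$$\hat I=\{(Z,f)\in\Hilb^\circ\times S^3V\mid f\hbox{ is apolar to $Z$ and to no proper subscheme}\}$$
is open in a vector bundle of rank $10$ over $\Hilb^\circ$. Put $I=\hat I/\C^*$, and let $\pi:I\to\PP$ be the projection.

\subsection{}\label{known}
Let $W$ be a second space of dimension $6$, and let $S\subset{\bf G}(2,W)$ be a general linear section of codimension $6$, a $K3$ surface of genus $8$. Let $\cF$ be the dual tautological bundle on $S$ and $L=\det\cF$. Iliev and Ranestad attach to $S$ a cubic $F(S)$ with $Q_f=\wedge^2W^*$. These cubics are dense in an irreducible hypersurface $D_{IR}\subset\PP$, which has degree $10$ by \cite{Jel}. We denote its equation by $i_{10}$. Our starting point is the following, from \cite{IR}, \cite{IR2} and \cite{RV}.

\begin{enumerate}
\item[(i)] Over a Zariski open subset of $\PP$ that meets $D_{IR}$, the varieties $VSP(F,10)$ form a smooth family of hyperk\"ahler $4$-folds of $K3^{[2]}$ type. The spaces $Q_f/I_Z(2)$ form a bundle $E$ of rank $4$, and $h=c_1(E)$ is ample. For general $F$ we have $VSP(F,10)=\Ap(F)=\pi^{-1}(F)$, and $Q_f$ generates the apolar ideal of $f$.
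\item[(ii)] $VSP(F(S),10)=S^{[2]}$. For $\xi\in S^{[2]}$ the $3$-space $\PP(E_\xi^*)\subset\PP(\wedge^2W)$ meets the Grassmannian in a quadric surface. If $\xi=\{p,q\}$, then $E_\xi^*=\cF_p^*\wedge\cF_q^*$ and the quadric is smooth. If $\xi$ is supported at $p$, the quadric is a cone of rank $3$ with vertex $p$. The class $h$ has degree $3$ on the curve of schemes supported at $p$.
\item[(iii)] The polarized $4$-folds in (i) have $20$ moduli (cf.\ also \cite[\S7]{Ma}).
\end{enumerate}

Thus $h=2L-3\delta$ on $S^{[2]}$, where $2\delta$ is the exceptional divisor. So $h$ has square $38$ and divisibility $2$, as was first observed by Mongardi.

\subsection{}
Let $\Delta\subset\PP$ be the closure of the set of cubics apolar to a Veronese surface. Ranestad and Voisin \cite{RV} proved that $\Delta$ is an irreducible hypersurface, and that $VSP(F,10)$ is singular along a $K3$ surface for general $F\in\Delta$.

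\begin{lemma}\label{nine}
If $F$ is apolar to a scheme of length at most $9$, then $F\in\Delta$.
\end{lemma}
\begin{proof}
An apolar scheme of minimal length is Gorenstein, and Gorenstein schemes of length at most $13$ are smoothable \cite{CJN}. So $f$ is a limit of sums of nine general cubes. The Gale transform of nine general points of $\PP^5$ lies on a smooth plane cubic, so the points themselves lie on an elliptic normal sextic (cf.\ \cite{EP}). A square root of its hyperplane bundle places this curve on a Veronese surface.
\end{proof}

\subsection{}\label{domain}
The orthogonal complement of $h$ in the Beauville--Bogomolov lattice is
$$\Lambda=II_{2,18}\oplus\begin{pmatrix}-2&1\\1&-10\end{pmatrix},\qquad \Lambda^*/\Lambda=\Z/19 .$$
Let $\cD^\bullet$ be one component of $\{\omega\in\Lambda_\C\mid(\omega,\omega)=0,\ (\omega,\bar\omega)>0\}$, and $\cD=\cD^\bullet/\C^*$. Let $O^+(\Lambda)$ be the stabilizer of $\cD$, and $\Gamma$ the subgroup that acts trivially on $\Lambda^*/\Lambda$. Then $O^+(\Lambda)=\Gamma\times\{\pm1\}$. The period space is $\cP=\cD/\Gamma$. The Heegner divisor $H_d\subset\cP$ is the image of the hyperplanes $x^\perp$, for $x$ primitive in $\Lambda^*$ with $x^2=-d/19$. It is irreducible when it is not empty. For $d\le38$ it is not empty exactly when $d=14$ or $d$ belongs to
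$$\mathcal E=\{2,8,10,12,18,22,32,34,38\}.$$
The divisor $H_{38}$ comes from the \emph{roots}, the vectors of square $-2$ in $\Lambda$. Let $\cD^\circ\subset\cD$ be the complement of the hyperplanes orthogonal to roots. By the global Torelli theorem (cf.\ \cite{Mar}) and \cite{DM}, the moduli stack of polarized $4$-folds of $K3^{[2]}$ type with square $38$ and divisibility $2$ is $[\cD^\circ/\Gamma]$.

On $S^{[2]}$ the vector $(3L-14\delta)/19$ lies in $\Lambda^*$ and has square $-14/19$. So a very general point of $D_{IR}$ has its period on $H_{14}$, and on no other $H_d$.

\subsection{}
The theorems are in the third section. There we replace the word ``general'' in \ref{known}(i) by an exact condition: the family extends smoothly over $F$ if and only if $F\notin\Delta$ (Theorem \ref{disc} and Corollary \ref{apolar}). Then we show that its period map identifies $(\PP\setminus\Delta)/PGL(V)$ with the complement of the $H_d$, $d\in\mathcal E$ (Theorem \ref{torelli}). This contains the answer to the closing problem of \cite{IR}, read with the correction \cite{IR2}. The second section prepares two modular forms. The central step is Proposition \ref{identity}, which says that one of them, multiplied by the Jacobian of the period map, is a power of $i_{10}$.

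For varieties of lines on cubic $4$-folds the corresponding theorems are due to Voisin \cite{Vo}, Laza \cite{La2} and Looijenga \cite{Lo}. For Debarre--Voisin $4$-folds the period map is birational by O'Grady \cite{OG}, and the Heegner divisors that it misses were studied in \cite{DHOV} and \cite{Ob}. From \cite{OG} we take the idea of deducing birationality from the uniqueness of a stable bundle. Ma \cite{Ma} already used a quasi-pullback of the Borcherds form to $\Lambda$, to construct canonical forms on fibre powers of the family. Our local estimates follow the Reid--Tai method, as applied in \cite{GHS}.

\subsection{Notation}\label{notation}
We put $G=SL(V)$. For $U\subset\PP$ we write $\hat U$ for the cone over $U$ without its vertex. A cubic $4$-fold with at most simple singularities is $G$-stable \cite{La1}. Singularities worse than $A_1$ and $A_2$ occur in codimension $3$, so the cubics that are not stable have codimension at least $3$ in $\PP$.

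\section{Geometry of the period domain and two Borcherds forms}

\subsection{}\label{lattices}
Let $K_1$ be the lattice generated by $D_5\oplus\Z w$, with $w^2=76$, and by $y+w/4$, where $y\in D_5^*$ has square $5/4$. Let $K_2$ be generated by $A_5\oplus\Z w$, with $w^2=114$, and by $y+w/6$, where $y\in A_5^*$ has square $5/6$. Both are even and positive definite, of rank $6$ and determinant $19$. Their roots are the $40$ roots of $D_5$ and the $30$ roots of $A_5$.

The vectors of $K_i^*$ are the $v=y'+jw/w^2$, where $j\in\Z$ and $y'$ lies in the dual of the root lattice, in the class of $-jy$ for $K_1$ and of $jy$ for $K_2$. In $D_5^*$ the classes $0,\pm y,2y$ contain $1,16,10$ vectors of square less than $2$, and these have square $0,\frac54,1$. In $A_5^*$ the classes $0,\pm y,\pm2y,3y$ contain $1,6,15,20$ such vectors, of square $0,\frac56,\frac43,\frac32$. This gives the number $n_i(d)$ of pairs $\pm v\in K_i^*$ with $v^2=2-d/19$:
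\[
\begin{array}{c|cccccccccc}
d&2&8&10&12&14&18&22&32&34&38\\ \hline
|j|&7,12&5&6&3&1&2&8&-&4&0\\
n_1(d)&17&16&10&16&16&10&1&0&1&1\\ \hline
|j|&8,11&3&4&2&7,12&5&1&6&-&0\\
n_2(d)&21&20&15&15&7&6&6&1&0&1
\end{array}
\]
Take $x_0\in\Lambda^*$ of square $-14/19$ and $v_0\in K_i^*$ of square $24/19$. Adjoining $x_0+v_0$ to $\Lambda\oplus K_i(-1)$ gives the even unimodular lattice $II_{2,26}$. A class in $K_i^*/K_i$ is determined up to sign by its square modulo $2$. Therefore each $x\in\Lambda^*$ of square $-d/19<0$ is the projection of exactly $n_i(d)$ roots of $II_{2,26}$.

\subsection{}\label{forms}
The Borcherds form $\Phi_{12}$ on the domain of $II_{2,26}$ has weight $12$ and character $\det$. Its zeros are the hyperplanes orthogonal to roots, each with multiplicity one \cite{Bor}. Divide it by one linear form $(r,\cdot)$ for each pair of roots $\pm r$ of $K_i$, and restrict to $\cD^\bullet$. The result is the quasi-pullback $\Psi_i$, a nonzero holomorphic function on $\cD^\bullet$ (cf.\ \cite{BKPS}, \cite{GHS}). It satisfies $\Psi_i(\gamma\omega)=\det(\gamma)\Psi_i(\omega)$ for $\gamma\in\Gamma$, and
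$$\Psi_1(c\omega)=c^{-32}\Psi_1(\omega),\qquad \Psi_2(c\omega)=c^{-27}\Psi_2(\omega).$$
As $32$ is even, $\Psi_1$ has character $\det$ under all of $O^+(\Lambda)$. Along a hyperplane over $H_d$ the form $\Psi_i$ vanishes to order $\sum_{k\ge1}n_i(k^2d)$. The orders of $\Psi_1$ and $\Psi_2$ are thus $16$ and $7$ over $H_{14}$, and both are $1$ over $H_{38}$. The product $\Psi_1\Psi_2$ vanishes over every $H_d$ with $d\in\mathcal E$.

Let $e\in\Lambda$ be primitive and isotropic. Since $\Lambda^*/\Lambda$ has no nonzero isotropic element, $\Lambda=\langle e,e'\rangle\oplus\Lambda_0$, where $(e,e')=1$ and $e'^2=0$. The points of $\cD^\bullet$ with $(\omega,e)=1$ are the vectors $e'+z-\frac12z^2e$, where $z\in\Lambda_0\otimes\C$ has imaginary part in the positive cone $C$.

\begin{lemma}\label{fourier}
In the expansion $\Psi_1(z)=\sum c_\ell\exp(2\pi i(\ell,z))$, every $\ell$ with $c_\ell\ne0$ satisfies $(\ell,v)\ge2$ for all nonzero $v\in\Lambda_0\cap\overline C$.
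\end{lemma}
\begin{proof}
We have $II_{2,26}=\langle e,e'\rangle\oplus II_{1,25}$. By the denominator formula \cite{Bor}, the Fourier exponents of $\Phi_{12}$ are positive multiples of primitive isotropic vectors $\rho$ in the closed positive cone of $II_{1,25}$, with $\rho^\perp/\rho$ the negative definite Leech lattice. Up to a constant, $\Psi_1$ is the restriction of a derivative of $\Phi_{12}$ in the directions of $K_1$. So it is enough to exclude $(\rho,v)=0$ and $(\rho,v)=1$.

In the first case $v$ is a multiple of $\rho$, and is orthogonal to no root. In the second case $\langle\rho,v\rangle$ is unimodular, with the Leech lattice as complement. A root orthogonal to $v$ has the form $b(v-v^2\rho)+\lambda$ with $\lambda$ in this complement, and $-2=-b^2v^2+\lambda^2$ forces $\lambda=0$. So $v$ is orthogonal to at most two roots. But $v$ is orthogonal to $K_1$, which has $40$.
\end{proof}

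\begin{lemma}\label{finite}
Let $T\in O^+(\Lambda)$ have finite order and fix a vector $\omega\in\cD^\bullet$. If $\rk(T-1)=2$, then $\Psi_1(\omega)=0$. If $\rk(T-1)=1$, then $T$ is the reflection in a root or in a vector of $\Lambda^*$ of square $-2/19$.
\end{lemma}
\begin{proof}
The image of $T-1$ in $\Lambda_\Q$ is orthogonal to $\omega$, hence negative definite. Let $R\subset R'$ be its intersections with $\Lambda$ and $\Lambda^*$. Then $[R':R]$ is $1$ or $19$. The orthogonal projection $\Lambda^*\to R^*$ is onto, so $(T-1)R^*\subset R'$. Put $k=\rk R$. The determinant of $T-1$ on $R$ is at most $2^k$ in absolute value, so
$$|\det R|=[R^*:R]\le2^k[R':R].$$
Therefore $|\det R|\le2^k$ or $|\det R'|\le2^k/19$. This settles the case $k=1$. For $k=2$ we use that a definite binary lattice of determinant $m$ has a nonzero vector with $|x^2|\le\sqrt{4m/3}$. So $R$ contains a root, or $R'$ contains a vector of square $-d/19$ with $d\in\{2,8,10\}$. In each case $\Psi_1$ vanishes on its orthogonal hyperplane.
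\end{proof}

\subsection{}
On the cone of nonzero isotropic vectors of $\Lambda_\C$, let $\eta$ be the contraction of the Poincar\'e residue of $d^{22}\omega/(\omega,\omega)$ with the Euler field. It is a $20$-form, and $\gamma^*\eta=\det(\gamma)\eta$ for $\gamma\in O(\Lambda_\C)$. For a map $\omega$ to this cone and a function $g$ we have $(g\omega)^*\eta=g^{20}\omega^*\eta$. The form $\omega^*\eta$ is nonzero exactly where $[\omega]$ is a submersion. In the coordinates $z$ of \ref{forms}, $\eta$ is a constant multiple of $dz_1\wedge\dots\wedge dz_{20}$.

\begin{proposition}\label{local}
Let $B$ be a polydisc with coordinates $(t,s)\in\C\times\C^{19}$. Let $\omega$ be a multivalued holomorphic map from $B\setminus\{t=0\}$ to $\cD^\bullet$, with monodromy $T\in O^+(\Lambda)$. Assume that $\omega^*\eta\not\equiv0$, and that $(\omega,\bar\omega)$ is bounded below by a positive constant. Then $\Psi_1(\omega)\,\omega^*\eta=\phi\,dt\wedge ds$ with $\phi$ holomorphic on $B$. If $\phi$ is not divisible by $t$, then one of the following holds near a general point of $\{t=0\}$.
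\begin{enumerate}
\item[(a)] $T=1$, and $\omega$ extends holomorphically with values in $\cD^\bullet$.
\item[(b)] $T$ is the reflection in a root $r$, and $\omega$ extends holomorphically in $(\sqrt t,s)$ with values in $\cD^\bullet$. In these coordinates $[\omega]$ is a local isomorphism that maps $\{t=0\}$ into $r^\perp$.
\end{enumerate}
\end{proposition}
\begin{proof}
The function $\phi$ is single valued, because $\Psi_1$ and $\eta$ have the same character. The map $[\omega]$ is a polarized variation of Hodge structure, so $T=T_se^N$, with $T_s$ of finite order $m$ and $N$ nilpotent and commuting with $T_s$. Put $t=u^m$ and $\tau=(\log t)/2\pi i$. By the nilpotent orbit theorem \cite{Sch}, $e^{-\tau N}[\omega]$ is locally represented by a nowhere zero vector $\omega_1(u,s)$ that is holomorphic also at $u=0$, and $e^{\tau N}\omega_1(0,s)\in\cD^\bullet$ for ${\rm Im}\,\tau\gg0$.

Write $\omega=g\omega'$, where $\omega'=e^{\tau N}\omega_1$. The norm of $\omega'$ grows at most like a power of $|\log|t||$. So $1/g$ extends holomorphically to $u=0$. After absorbing a unit in $\omega_1$ we have $\omega=t^{-b}\omega'$ with $b\ge0$ rational. Comparing monodromies gives
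$$T_s\,\omega_1(0,s)=\alpha\,\omega_1(0,s),\qquad\alpha=e^{-2\pi ib}.$$
Since $e^{\tau N}$ preserves $\eta$, the form $\omega'^*\eta$ has at most a logarithmic pole along $u=0$, and no pole if $N=0$. Near a general point we may therefore write
$$\omega'^*\eta=t^a\cdot{\rm unit}\cdot\frac{dt}t\wedge ds,$$
with $a\ge0$, and $a>0$ if $N=0$. Let $c$ be the order of $\Psi_1(\omega')$ in $t$. If $N=0$, then $c\ge0$.

Suppose $N\ne0$. Let $\Sigma$ be the image of $N$ if $N^2=0$, and the image of $N^2$ otherwise. As for any degeneration of $K3$ type, $\Sigma$ is a rational isotropic plane or line, and $N(y)=(y,e)v-(y,v)e$ for a primitive $e\in\Sigma\cap\Lambda$ and some $v\in\Lambda_0\otimes\Q$. No point of $\cD^\bullet$ is orthogonal to a nonzero real isotropic vector, so $\omega_1(0,s)$ is orthogonal to no nonzero real vector of $\Sigma$. In the coordinates of \ref{forms} the map $[\omega]$ is thus $z=\tau v+z'(u,s)$, with $z'$ holomorphic and $0\ne v\in\overline C$. By Lemma \ref{fourier},
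\begin{equation}\label{cusp}
c\ge2/n\quad\hbox{for every integer $n>0$ with }nv\in\Lambda_0 .
\end{equation}

In all cases $a+c>0$, and
$$1+{\rm ord}_t\,\phi=(32-20)b+a+c .$$
Hence $\phi$ is holomorphic. Assume from now on that $12b+a+c=1$. Then $b<1/12$, so either $b=0$ or $\alpha$ has order greater than $12$. We will use the following remark. If a coordinate of $[\omega]$ is holomorphic in $(u,s)$, and the monodromy multiplies it by $e^{2\pi ia_j}$ with $0\le a_j<1$, then it is divisible by $t^{a_j}$. Hence $a\ge\sum a_j$, the sum being taken over all coordinates of this kind.

First we exclude $N\ne0$. The restriction of $T$ to $\Sigma\cap\Lambda$ has finite order, and the linear form $(\omega_1(0,s),\cdot)$ on $\Sigma$ is an eigenvector. So $\alpha$ has order at most $6$, and $b=0$. Then $Te-e$ is orthogonal to $\omega_1(0,s)$, so $Te=e$. Therefore $T$ acts by $z\mapsto\gamma z+w$, with $\gamma\in O(\Lambda_0)$ of finite order and $w\in\Lambda_0$, and $v$ is the average of the $\gamma^kw$. Diagonalize $\gamma$, and put the origin of its nontrivial eigenspaces at the fixed point. The eigenvalues are closed under conjugation, so the remark gives $a\ge\frac12\rk(\gamma-1)$. As $c>0$, this rank is $0$ or $1$. If it is $0$, then $v\in\Lambda_0$ and $c\ge2$ by (\ref{cusp}). If it is $1$, then $2v\in\Lambda_0$, so $c\ge1$ and $a\ge\frac12$. Both are impossible.

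So $N=0$, and $T$ fixes the point $[\omega_0]\in\cD$, where $\omega_0=\omega_1(0,s)$. Near this point $T$ is linear, with eigenvalues $\alpha_j/\alpha$, where the $\alpha_j$ are its eigenvalues on $\langle\omega_0,\bar\omega_0\rangle^\perp$. Suppose $b>0$, and let $n>12$ be the order of $\alpha$. One of the numbers $x=\frac12-\frac1{2n},\ \frac12-\frac1n,\ \frac12-\frac2n$ has exact denominator $n$. The Galois conjugates $e^{\pm2\pi ix}$ of $\alpha$ differ from $\alpha$ and $\bar\alpha$, so they are among the $\alpha_j$. They give $a\ge(x+b)+(1-x+b)>1$, which is impossible. Hence $b=0$, $T\omega_0=\omega_0$ and $a\ge\frac12\rk(T-1)$.

If $T=1$ we have (a). If $\rk(T-1)=2$, then $a\ge1$, and $c>0$ by Lemma \ref{finite}, which is impossible. There remains a reflection, so that $m=2$ and $a\ge\frac12$. A vector of square $-2/19$ would give $c\ge17/2$. So $T$ is the reflection in a root, and $c\ge\frac12$. Then $a=\frac12$, which means that $\omega^*\eta$ is a unit times $du\wedge ds$. This is (b).
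\end{proof}

\section{The family of varieties $VSP(F,10)$ and its period map}

\subsection{}
Consider the map
$$\mu:V^{10}\to S^3V,\qquad(l_1,\dots,l_{10})\mapsto l_1^3+\dots+l_{10}^3 .$$
The set where the ten cubes are linearly independent is an \'etale Galois cover of the open subset of $\hat I$ where $Z$ is reduced. The group permutes the $l_i$ and multiplies them by cube roots of unity. As $\dim V=6$, it preserves the form $d^6l_1\wedge\dots\wedge d^6l_{10}$. So this form descends to a rational form $\Theta$ on $\hat I$.

\begin{lemma}\label{volume}
The form $\Theta$ is regular and nowhere zero on $\hat I$.
\end{lemma}
\begin{proof}
The schemes with at most eight points in their support have codimension at least $2$ in $\Hilb^\circ$. Indeed, near each of its points $Z$ is defined in a smooth $3$-fold by the submaximal Pfaffians of a skew matrix of odd size \cite{BE}. Add to the entries arbitrary small polynomials of some large degree. This is a flat deformation of $Z$ over a smooth base. A point of corank at least $5$ occurs in codimension at least $10-3$ in the base. At a point of corank $3$ the scheme is cut out by three functions whose jets vary freely. So a point of length at least $3$, or two points of length $2$, occur in codimension at least $2$. Since $\Hilb^\circ$ is smooth, codimension cannot increase under pullback, and the claim follows.

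It remains to let two points collide. Write $l=a^{1/3}(1,p)$ with $p\in\C^5$, so that $d^6l=\frac13a\,da\wedge d^5p$. Let the two points be $p\pm\epsilon(1,y)$, with $y\in\C^4$ and coefficients $a_1,a_2$. Their contribution to a coordinate system on $\hat I$ is
$$p,\quad y,\quad\epsilon^2,\quad r=a_1+a_2,\quad r'=\epsilon(a_1-a_2).$$
At $\epsilon=0$ we have $r'\ne0$, since $f$ is apolar to no proper subscheme. Up to a constant, $d^6l_1\wedge d^6l_2$ equals
$$(r'^2-\epsilon^2r^2)\,dr\wedge dr'\wedge d(\epsilon^2)\wedge d^4y\wedge d^5p,$$
which is regular and nonzero there.
\end{proof}

\begin{lemma}\label{submersion}
A general point $F$ of any irreducible hypersurface $D\subset\PP$ is the image of a point $(Z,F)\in I$ such that $Z$ is reduced and $\pi$ is smooth at $(Z,F)$.
\end{lemma}
\begin{proof}
The preimage under $\mu$ of the closed cone over $D$ contains $0$, so it is a hypersurface. It is therefore enough to show that the locus where the cubes are dependent, or $d\mu$ is not surjective, contains no hypersurface. By Terracini's lemma the second condition means that some cubic in $\PP(V)$ is singular at all the $[l_i]$.

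Suppose there is such a hypersurface. By symmetry we may assume that its equation involves $l_{10}$. For general $l_1,\dots,l_9$ it gives a hypersurface $Y$ of points $[l_{10}]$. The cubics singular at nine general points form a pencil \cite{AH}. Either all members contain $Y$, or each point of $Y$ is singular on some member. In the latter case Bertini's theorem shows that the pencil has a fixed component or a nonreduced member. In every case some member is the union of a hyperplane and a quadric. The hyperplane contains at most five of the nine points. So the quadric is singular at four of them, and has rank at most $2$. The cubic then consists of three hyperplanes, counted with multiplicity, and each of the nine points lies on two of them. This is impossible, since $18>3\cdot5$.
\end{proof}

\subsection{}\label{periods}
Let $U_0\subset\PP$ be a dense $G$-invariant open set of smooth cubics over which $\pi$ is smooth and proper, with fibres $VSP(F,10)$. For $f\in\hat U_0$ the quotient $\Theta/d^{56}f$ is a holomorphic volume form on $VSP(F,10)$. It is the square of a symplectic form $\sigma_f$, which is unique up to sign. The class of $\sigma_f$ is a multivalued map
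$$\omega:\hat U_0\to\cD^\bullet$$
with monodromy in $O^+(\Lambda)$. It is constant along $G$-orbits. When $f$ is multiplied by $c$, the forms $\Theta$ and $d^{56}f$ are multiplied by $c^{20}$ and $c^{56}$. So $\omega$ is homogeneous of degree $-18$.

Let $\nu$ be the contraction of $d^{56}f$ with the $36$ vector fields given by a basis of $\mathfrak{gl}(V)$. It is a $20$-form of degree $56$, and it is nonzero at stable points. Both $\nu$ and $\omega^*\eta$ are annihilated by these vector fields, so
$$\omega^*\eta=J\,\nu$$
for a function $J$, defined up to sign. It is homogeneous of degree $-18\cdot20-56=-416$, and it is not identically zero by \ref{known}(iii).

\begin{proposition}\label{identity}
The product $J\cdot\Psi_1(\omega)$ is a nonzero constant multiple of $i_{10}^{16}$. Near a general point of $\hat D_{IR}$ the map $\omega$ is holomorphic with values in $\cD^\bullet$, and $J\ne0$.
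\end{proposition}
\begin{proof}
The product is single valued and holomorphic on $\hat U_0$, and homogeneous of degree $-416+18\cdot32=160$. Let $D$ be a prime divisor in $\PP\setminus U_0$. It is $G$-invariant, and its general point is stable by \ref{notation}. Through a general point of $\hat D$ choose a $20$-dimensional polydisc $B$, transversal to the $GL(V)$-orbit, with $B\cap\hat D=\{t=0\}$. By Lemma \ref{submersion}, the fibres of $\hat I$ over the points of $B$ contain a continuous family of small balls. So the integral of $\sigma_f^2\wedge\bar\sigma_f^2$ over $VSP(F,10)$ is bounded below by a positive constant. By the Fujiki relation the same holds for $(\omega,\bar\omega)$. Proposition \ref{local} now shows that the product extends across the general point of $\hat D$. By Hartogs' theorem it is a polynomial of degree $160$.

For $D=D_{IR}$ the map $[\omega]$ is holomorphic on $B$ by \ref{known}(i), and it maps $\{t=0\}$ into a hyperplane over $H_{14}$. As in the proof of \ref{local}, $\omega=t^{-b}\omega_1$ with $b\ge0$ and $\omega_1:B\to\cD^\bullet$ holomorphic. The product vanishes to order at least $12b+16+{\rm ord}_t\,\omega_1^*\eta$. But $i_{10}^{16}$ has degree $160$ already. So the quotient is constant, $b=0$, and $\omega_1^*\eta$ is not divisible by $t$.
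\end{proof}

\begin{proposition}\label{birational}
The period map $\PP\git G\dashrightarrow\cP$ is birational.
\end{proposition}
\begin{proof}
We show that $X=VSP(F,10)$ determines $E$, and that $(X,E)$ determines $F$. We begin on the Hilbert square.

\begin{lemma}\label{square}
For $F=F(S)$, and hence for general $F$, we have $H^0(E^*)=0$, the map $Q_f\to H^0(E)$ is injective, and $\dim\Hom(E,S^2E)\le21$.
\end{lemma}
\begin{proof}
By \ref{known}(ii), the pullback of $E$ to the complement of the diagonal in $S\times S$ is $\cF\boxtimes\cF$. Sections extend across the diagonal. This gives the first two statements.

Bott's theorem on ${\bf G}(2,W)$ shows that $\cF(-i)$ has no cohomology for $1\le i\le6$, and that $S^3\cF(-i)$ has none for $1\le i\le7$. From the Koszul complex of $S$ we get $H^0(\cF)=W^*$ and $H^0(S^3\cF\otimes L^{-1})=0$. Hence
$$\Hom(\cF,S^2\cF)=W^*=\Hom(\cF,L).$$
Now $S^2(\cF\boxtimes\cF)=(S^2\cF\boxtimes S^2\cF)\oplus(L\boxtimes L)$. The second summand is spanned by a local equation $\kappa\in S^2E$ of the quadric surfaces of \ref{known}(ii). A homomorphism from $\cF\boxtimes\cF$ to either summand is therefore multiplication by a unique element of $W^*\otimes W^*$, followed by projection. It descends to the reduced locus of $S^{[2]}$ only if this element lies in $\wedge^2W^*$. So every homomorphism $E\to S^2E$ has the form
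$$e\mapsto\alpha\cdot e+\kappa^{-1}(\beta,e)\,\kappa,\qquad\alpha,\beta\in\wedge^2W^*.$$
The first term is regular everywhere. If the second is regular along the exceptional divisor, then $\beta$ lies in the image of $\kappa:E^*\to E$. So $\beta$ vanishes at the vertex of each quadric cone, that is, on all of $S$. Such $\beta$ form a space of dimension $6$, and $15+6=21$. The statements for general $F$ follow by semicontinuity.
\end{proof}

Let $F$ be very general. Then $\Pic X=\Z h$, and the Hodge classes of degree $4$ are spanned by $h^2$ and $c_2(X)$. A nonzero torsion free quotient of $E$ is globally generated, and it is not trivial because $H^0(E^*)=0$. So its first Chern class is a positive multiple of $h$, and $E$ is slope stable. Write $8c_2(E)-3h^2=xh^2+yc_2(X)$, specialize to $S^{[2]}$, and pull back to $S\times S$ minus the diagonal. As $L^2=14$ and $c_2(\cF)=5$, the left side becomes $24({\rm pt}_1+{\rm pt}_2)=c_2(S\times S)$. This class and $(L_1+L_2)^2$ are independent modulo the class of the diagonal, so $x=0$ and $y=1$. By \cite[Theorem 1.4]{OG}, a general polarized $4$-fold of square $38$ and divisibility $2$ carries only one slope stable bundle of rank $4$ with $c_1=h$ and $8c_2-3c_1^2=c_2(X)$. So $X$ determines $E$.

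Let $p:\cZ\to X$ be the universal scheme and $\cA_k=p_*\cO_\cZ(k)$. The form $f$ is an isomorphism $\cO_\cZ(3)\cong\omega_{\cZ/X}$, so $\cA_k^*\cong\cA_{3-k}$. There are dual exact sequences
\begin{equation}\label{seq}
0\to E\to\cA_2\to V\otimes\cO_X\to0,\qquad0\to V^*\otimes\cO_X\to\cA_1\to E^*\to0 .
\end{equation}
Since $c_1(\cA_k)$ is an affine function of $k$, it equals $(2k-3)h$. Thus $S^2E$ and $\cA_4$ both have rank $10$ and first Chern class $5h$. As $f$ is general, the quadrics $Q_f$ embed $\PP(V)$, and hence they embed $\cZ$ in $\PP(E^*)$. By (\ref{seq}) the image of a general $Z$ is its Gale transform. This is a set of ten general points of $\PP^3$, which lies on no quadric. So the multiplication $S^2E\to\cA_4$ is an isomorphism at one point, and therefore everywhere.

Multiplication now gives a map $S^2V^*\to\Hom(E,\cA_4)=\Hom(E,S^2E)$. A quadric in its kernel contains every $Z$, so it lies in the kernel of $Q_f\to H^0(E)$. By Lemma \ref{square} the map is bijective. For a vector $e$ in the fibre $E_Z$, the evaluation $\Hom(E,S^2E)\to S^2E_Z$ at $e$ thus has image $e\cdot H^0(\cO_Z(2))$. It fails to be surjective exactly when $e$ vanishes at a point of $Z$. So $(X,E)$ determines the reduced subscheme $\cZ\subset\PP(E^*)$, together with $\cO_\cZ(2)$ and $\cO_\cZ(3)=\omega_{\cZ/X}$, and hence with $\cO_\cZ(1)$. By (\ref{seq}) and $H^0(E^*)=0$ we have $V^*=H^0(\cO_\cZ(1))$, and $Q_f$ is the sum of the spaces $I_Z(2)$. Finally $Q_f$ determines $F$. So the period map, which is dominant, has degree one.
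\end{proof}

\begin{theorem}\label{disc}
The family of polarized $4$-folds $(VSP(F,10),h)$ over $U_0$ extends to a smooth projective family $\cX\to\PP\setminus\Delta$ of polarized hyperk\"ahler $4$-folds $(X_F,h)$. It has no smooth proper extension over any point of $\Delta$. The hypersurface $\Delta$ has degree $832$. No $X_F$ has its period on a divisor $H_d$ with $d\in\mathcal E$.
\end{theorem}
\begin{proof}
By Proposition \ref{identity}, along each prime divisor in $\PP\setminus U_0$ we are in case (a) or case (b) of Proposition \ref{local}, and along $D_{IR}$ we are in case (a). Let $\Delta'$ be the union of the divisors of type (b), and put $U=\PP\setminus\Delta'$. We prove the theorem for $\Delta'$, and then show that $\Delta'=\Delta$.

The monodromy is trivial around the divisors of type (a), so locally on $\hat U$ the map $\omega$ is single valued and is holomorphic outside codimension $2$. As $\cD^\bullet\cong\cD\times\C^*$ is Stein, it extends everywhere. The function $J$ extends as well. By Proposition \ref{identity} it has no zeros in $\hat U$, and $\Psi_1(\omega)$ vanishes only on $\hat D_{IR}$. Along a divisor of type (b), $J$ is a unit times $t^{-1/2}$. So $J^{-2}$ is a reduced equation of $\Delta'$, and
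$$\deg\Delta'=2\cdot416=832.$$
Each component of $\Delta'$ gives a prime divisor of $\PP\git G$ that dominates $H_{38}$. By Proposition \ref{birational} there is only one such divisor, so $\Delta'$ is irreducible.

In the same way $\Psi_2(\omega)^2$ is a polynomial, of degree $2\cdot27\cdot18=972$. It is divisible by $J^{-2}$ and by $i_{10}^{14}$. Since $832+140=972$, it has no other zeros. Thus $(\Psi_1\Psi_2)(\omega)$ vanishes in $\hat U$ only on $\hat D_{IR}$. For $d\in\mathcal E$ the preimage of $H_d$ in $U$ is therefore contained in $D_{IR}$. It is empty or of pure codimension one, so it is empty by \ref{domain}.

In particular $[\omega]$ takes values in $\cD^\circ$. The pullback of the universal family over $[\cD^\circ/\Gamma]$ is a smooth proper family $\cX\to U$ that extends the given one. There is no such extension over a point of $\Delta'$, since the local monodromy on $H^2$ contains a reflection.

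\begin{lemma}\label{open}
The birational map $\chi:\pi^{-1}(U)\dashrightarrow\cX$ is an open embedding, and $\cX$ is projective over $U$.
\end{lemma}
\begin{proof}
As $\cX$ is proper over $U$, the map $\chi$ is defined outside codimension $2$. On the pullback of $\cX$ to $\hat U$, the form $\sigma_f^2\wedge d^{56}f$ is holomorphic and nowhere zero, because $\omega$ takes values in $\cD^\bullet$. Its pullback by $\chi$ is $\Theta$. By Lemma \ref{volume}, $\chi$ is \'etale, and hence an open embedding, wherever it is defined. The part of $\cX$ over a prime divisor of $U$ is irreducible, and by Lemma \ref{submersion} it meets the image. So $\chi$ is an isomorphism in codimension one.

Let $\cL$ be the pullback to $I$ of a very ample line bundle on the symmetric product ${\rm Sym}^{10}\PP(V)$, and let $\cL'$ be the corresponding line bundle on $\cX$. On a very general fibre $\cL'$ is a positive multiple of $h$. The same then holds on every fibre, so $\cL'$ is relatively ample. As $U$ is affine, the sections of some power of $\cL'$ embed $\cX$ in a projective space over $U$. They are also the sections of the same power of $\cL$ on $\pi^{-1}(U)$, where they have no base points. So $\chi$ is defined everywhere.
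\end{proof}

It follows that $\pi$ is smooth over $U$. A general ternary sextic is a sum of ten sixth powers \cite{AH}. So a general $F\in\Delta$ is defined by $l_1^3+\dots+l_{10}^3$, where the $[l_i]$ are general points of a Veronese surface. The secant variety of this surface is a cubic that is singular at all ten points. By Terracini's lemma $\pi$ is not smooth at the corresponding point of $I$. Hence $\Delta\subset\Delta'$, and both are irreducible hypersurfaces.
\end{proof}

\begin{corollary}\label{apolar}
For every $F\notin\Delta$ the scheme $\Ap(F)$ is an open subscheme of $X_F$. If moreover $f$ is a sum of ten cubes, which holds outside codimension $2$, then $VSP(F,10)$ is an irreducible $4$-fold birational to $X_F$, and $\Ap(F)$ is a smooth symplectic dense open subset of it. If in addition all members of $VSP(F,10)$ impose independent conditions on cubics, then $VSP(F,10)\cong X_F$.
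\end{corollary}
\begin{proof}
We first show that no derivative $\partial_af$, with $0\ne a\in V^*$, has rank at most $2$. For fixed $a$ the cubics with this property form an irreducible set. Its general member is $l_1^3+l_2^3+g$, where $g$ is a general cubic in five variables. By \cite{AH}, $g$ has a $5$-dimensional family of presentations as a sum of eight cubes. The fibres of $\pi$ over $\PP\setminus\Delta$ have dimension at most $4$. In view of Lemma \ref{nine}, the general member therefore lies in $\Delta$, and so do all members.

Hence the $15$ quadrics $Q_f$ embed $\PP(V)$, since they project its second Veronese image from a space that misses the secant variety. At least $11$ of them contain a given $Z\in\Ap(F)$, so $Z$ embeds in $\PP^3$. By Lemma \ref{nine}, $Z$ is an apolar scheme of minimal length, so it is Gorenstein. Therefore $\Ap(F)=\pi^{-1}(F)$, and this is open in $X_F$ by Lemma \ref{open}.

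If $f$ is a sum of ten cubes, these are independent by Lemma \ref{nine}. So the reduced apolar schemes form a dense open subset of the irreducible variety $\Ap(F)$, and $VSP(F,10)$ is the closure of $\Ap(F)$. The bound on the codimension is Lemma \ref{submersion}. Under the last assumption $\Ap(F)$ is complete, so it is all of $X_F$.
\end{proof}

\begin{theorem}\label{torelli}
Every cubic outside $\Delta$ is stable, and the period map of $\cX$ is an isomorphism
$$(\PP\setminus\Delta)/PGL(V)\ \cong\ \cP\setminus\bigcup_{d\in\mathcal E}H_d .$$
Thus two cubics $F,F'\notin\Delta$ are projectively equivalent if and only if $(X_F,h)\cong(X_{F'},h)$. A polarized $4$-fold of $K3^{[2]}$ type with square $38$ and divisibility $2$ is one of the $(X_F,h)$ if and only if its period lies on none of $H_2$, $H_8$, $H_{10}$, $H_{12}$, $H_{18}$, $H_{22}$, $H_{32}$, $H_{34}$.
\end{theorem}
\begin{proof}
Put $U=\PP\setminus\Delta$. The period map factors through a morphism $\wp:U\git G\to\cP$ of normal varieties, which is birational by Proposition \ref{birational}. At stable points $J\nu\ne0$, so $[\omega]$ is a submersion there and $\wp$ has finite fibres on their image. Let $Y\subset U$ be the set of points that are not stable. It is the preimage of its image $\overline Y\subset U\git G$. The fibres of the quotient map have dimension at least $35$, so by \ref{notation} both $Y$ and $\overline Y$ have codimension at least $3$. Hence $\wp$ contracts no divisor. The variety $\cP$ has finite quotient singularities, so it is $\Q$-factorial, and the exceptional locus of a birational morphism to it is empty or of pure codimension one. Therefore $\wp$ is an open embedding.

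Suppose that $Y$ is not empty. It contains a closed orbit, and hence a point $F$ fixed by a subgroup $\C^*\subset G$. As $\wp$ is an open embedding, the image of $F$ has a neighbourhood $M$ that is the quotient of a ball by a finite group. Let $M'\subset U$ be its preimage. The group $G$ acts properly with finite stabilizers on $M'\setminus Y$, and removing a subset of codimension $3$ from a manifold does not change $H^4$. So in equivariant cohomology
$$H^4_G(M',\Q)=H^4_G(M'\setminus Y,\Q)=H^4(M\setminus\overline Y,\Q)=0 .$$
But the class $c_2(V)\in H^4_G(M',\Q)$ restricts at $F$ to $-\frac12\sum w_i^2$ times the generator of $H^4(B\C^*,\Q)$, where the $w_i$ are the weights of $\C^*$ on $V$. This is not zero. So $Y$ is empty, and $U\git G$ is the orbit space.

The image of $\wp$ is affine, so its complement is a union of prime divisors. As $\Delta$ is irreducible, the units on $U$ are constant. So these divisors are linearly independent in $\Pic(\cP)\otimes\Q$. By \cite{BLMM} this space is spanned by Heegner divisors. By \cite{Bru} their span has dimension $1+s$, where $s$ is the dimension of the space of cusp forms of weight $11$ for the dual Weil representation of $\Lambda^*/\Lambda$. The dimension formula in \cite{Bru} gives
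$$1+s=10+\frac{10\cdot11}{12}-\frac52-\frac{11}3-4=9 .$$
Here $10$ is the number of elements of $\Lambda^*/\Lambda$ up to sign. The terms $\frac52$ and $\frac{11}3$ come from the elliptic points, and $4=(1+4+5+6+7+9+11+16+17)/19$ comes from the cusp. So the complement of the image has at most nine components. By Theorem \ref{disc} it contains the nine divisors $H_d$ with $d\in\mathcal E$. The last two statements follow from the Torelli theorem recalled in \ref{domain}.
\end{proof}

One point is left open. For special $F$ the $4$-fold $X_F$ is defined as a limit, and Corollary \ref{apolar} describes only an open part of it by apolar schemes. We have not shown that this part is nonempty for every $F\notin\Delta$, and we have not determined for which $F$ it is all of $X_F$. The Grassmannian compactification of \cite{IR} may be better suited to this than the Hilbert scheme.

\begin{problem}
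Does the map $Z\mapsto Q_f/I_Z(2)$ extend to an embedding of $\cX$ in the Grassmann bundle of rank $4$ quotients of $Q_f$ over all of $\PP\setminus\Delta$?
\end{problem}

\begin{thebibliography}{BLMM}
\bibitem[AH]{AH} J. Alexander, A. Hirschowitz, Polynomial interpolation in several variables, J. Algebraic Geom. 4 (1995).
\bibitem[BLMM]{BLMM} N. Bergeron, Z. Li, J. Millson, C. Moeglin, The Noether--Lefschetz conjecture and generalizations, Invent. Math. 208 (2017).
\bibitem[Bor]{Bor} R. Borcherds, Automorphic forms on $O_{s+2,2}({\bf R})$ and infinite products, Invent. Math. 120 (1995).
\bibitem[BKPS]{BKPS} R. Borcherds, L. Katzarkov, T. Pantev, N. Shepherd-Barron, Families of $K3$ surfaces, J. Algebraic Geom. 7 (1998).
\bibitem[Bru]{Bru} J. H. Bruinier, On the rank of Picard groups of modular varieties attached to orthogonal groups, Compositio Math. 133 (2002).
\bibitem[BE]{BE} D. Buchsbaum, D. Eisenbud, Algebra structures for finite free resolutions, and some structure theorems for ideals of codimension 3, Amer. J. Math. 99 (1977).
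\bibitem[CJN]{CJN} G. Casnati, J. Jelisiejew, R. Notari, Irreducibility of the Gorenstein loci of Hilbert schemes via ray families, Algebra Number Theory 9 (2015).
\bibitem[DHOV]{DHOV} O. Debarre, F. Han, K. O'Grady, C. Voisin, Hilbert squares of $K3$ surfaces and Debarre--Voisin varieties, arXiv:1901.04032.
\bibitem[DM]{DM} O. Debarre, E. Macr\`i, On the period map for polarized hyperk\"ahler fourfolds, Int. Math. Res. Not. (2019).
\bibitem[EP]{EP} D. Eisenbud, S. Popescu, The projective geometry of the Gale transform, J. Algebra 230 (2000).
\bibitem[GHS]{GHS} V. Gritsenko, K. Hulek, G. K. Sankaran, The Kodaira dimension of the moduli of $K3$ surfaces, Invent. Math. 169 (2007).
\bibitem[IR]{IR} A. Iliev, K. Ranestad, $K3$ surfaces of genus 8 and varieties of sums of powers of cubic fourfolds, Trans. Amer. Math. Soc. 353 (2001), 1455--1468.
\bibitem[IR2]{IR2} A. Iliev, K. Ranestad, Addendum to \cite{IR}, arXiv:math/0611533.
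\bibitem[Jel]{Jel} J. Jelisiejew, VSPs of cubic fourfolds and the Gorenstein locus of the Hilbert scheme of 14 points on ${\bf A}^6$, Linear Algebra Appl. 557 (2018).
\bibitem[La1]{La1} R. Laza, The moduli space of cubic fourfolds, J. Algebraic Geom. 18 (2009).
\bibitem[La2]{La2} R. Laza, The moduli space of cubic fourfolds via the period map, Ann. of Math. 172 (2010).
\bibitem[Lo]{Lo} E. Looijenga, The period map for cubic fourfolds, Invent. Math. 177 (2009).
\bibitem[Ma]{Ma} S. Ma, Kodaira dimension of universal holomorphic symplectic varieties, arXiv:2001.04328.
\bibitem[Mar]{Mar} E. Markman, A survey of Torelli and monodromy results for holomorphic-symplectic varieties, in: Complex and differential geometry, Springer, 2011.
\bibitem[Ob]{Ob} G. Oberdieck, Gromov--Witten theory and Noether--Lefschetz theory for holomorphic-symplectic varieties, with an appendix by J. Song, arXiv:2102.11622.
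\bibitem[OG]{OG} K. O'Grady, Modular sheaves on hyperk\"ahler varieties, Algebr. Geom. 9 (2022).
\bibitem[RV]{RV} K. Ranestad, C. Voisin, Variety of power sums and divisors in the moduli space of cubic fourfolds, Doc. Math. 22 (2017).
\bibitem[Sch]{Sch} W. Schmid, Variation of Hodge structure: the singularities of the period mapping, Invent. Math. 22 (1973).
\bibitem[Vo]{Vo} C. Voisin, Th\'eor\`eme de Torelli pour les cubiques de $\PP^5$, Invent. Math. 86 (1986).
\end{thebibliography}
\end{document}
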